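\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\EMD}{\mathrm{EMD}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\emd}[1]{\|#1\|_{\EMD}}

\title{Constant-Factor Estimation of Planar Earth Mover Distance\\ in a Stream Requires Superpolylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
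\maketitle

\begin{abstract}
We consider the task of estimating the Earth Mover Distance (EMD) between red and blue points of the grid $[\Delta]^2$ in one pass over a stream. An $O(\log\Delta)$-approximation in polylogarithmic space was given in (Indyk, STOC 2004), and in 2006 Indyk asked whether polylogarithmic space suffices for a constant factor. We show that it does not. Every constant-factor approximation needs $(\log\Delta)^{\Omega(\log\log\log\Delta)}$ bits, even on streams of at most $\Delta$ insertions. Moreover, for every constant $\kappa\geq1$, an algorithm with $(\log\Delta)^\kappa$ bits has approximation factor at least $(\log\Delta)^{2^{-O(\kappa)}}$. Thus the best factor achievable in polylogarithmic space is polynomial in $\log\Delta$.

The same bounds hold for the dimension of linear sketches with arbitrary real entries. Earlier lower bounds for large constant factors did not go beyond logarithmic space. Our proof splits a planted vector into a head and a residual. Noise of negligible norm hides the residual from the algorithm, and the head has almost the same distribution whether the distance is small or large.
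\end{abstract}

\section{Introduction}

The Earth Mover Distance is a basic measure of similarity between point sets. Given multisets $R,B\subseteq[\Delta]^2$ with $n$ points each, $\EMD(R,B)$ is the least total length of a perfect matching between them. It is widely used to compare images and distributions, since it changes little when points move a little.

When the points arrive in a stream, one would like to estimate this cost without storing them. Indyk~\cite{Ind04} obtained an $O(\log\Delta)$-approximation in polylogarithmic space from the embedding of EMD into $\ell_1$~\cite{Cha02,IT03}. He gave the same guarantee for the cost of a minimum spanning tree, and there the factor was soon improved to $1+\eps$~\cite{FIS05}. For EMD, Andoni, Do Ba, Indyk and Woodruff~\cite{ABIW09} obtained a factor $O(1/\eps)$, but with space $\Delta^{\eps}$. Whether a constant factor is possible with $(\log n+\log\Delta)^{O(1)}$ bits is a question of Indyk, listed as Problem~7 in~\cite{McG06}. It has been raised repeatedly since, see, e.g., \cite{ANOY14,YO14,CJLW22}, and a version for sketches is Problem~49 of the same collection~\cite{IMNO11}.

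Much more is known about embeddings than about algorithms. Naor and Schechtman~\cite{NS07} showed that embedding planar EMD into $\ell_1$ requires distortion $\Omega(\sqrt{\log\Delta})$. Gartland and Ostrovskii~\cite{GO26} recently improved this to the optimal $\Omega(\log\Delta)$, see also~\cite{GORY26}. Andoni, Krauthgamer and Razenshteyn~\cite{AKR15} converted sketches of norms into embeddings, and deduced that the size and the approximation factor of a sketch for EMD cannot both be constant. However, this route cannot answer Indyk's question. It turns $s$ bits and factor $D$ into an embedding with distortion $O(sD)$ at best, and distortion $O(\log\Delta)$ is achievable. So it gives no information once $s$ exceeds $\log\Delta$.

A different kind of argument is common for matrix problems. To prove their lower bound for residual error estimation, Li, Lin and Woodruff~\cite{LLW24} plant a matrix under Gaussian noise and split it into its leading components and a residual. They condition on the leading components, and use~\cite{LW16} to show that the noise absorbs the residual, in the sense that the sketch barely moves in total variation distance. Our argument for EMD has a similar shape, with two differences. The split must depend on the algorithm, which need not be linear. Also, the algorithm does learn the head, so the head must be made useless to it.

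\subsection{Our Contributions}

We answer Indyk's question in the negative. Theorem~\ref{thm:main} shows that a one-pass algorithm with $(\log\Delta)^\kappa$ bits has approximation factor
\[
D\geq \frac{(\log\Delta)^{2^{-C\kappa}}}{C\kappa},
\]
where $C$ is an absolute constant. In particular, a constant factor, or even a factor $(\log\log\Delta)^{O(1)}$, requires $(\log\Delta)^{\Omega(\log\log\log\Delta)}$ bits. The hard streams contain only insertions and have $n\leq\Delta$. Theorem~\ref{thm:linear} gives the same bound for the dimension of real linear sketches.

The proof has three parts. First, we encode a tree with some marked nodes as a point configuration whose EMD is proportional to the fraction of root-to-leaf paths that meet a mark. Second, we show that after adding noise, an algorithm with $S$ bits effectively sees only $S^{O(1)}$ nodes of the tree, from sets that it must fix in advance. Third, we make the number of nodes on each level random. To see a node together with something below it, the algorithm has to guess the size of that level. It can therefore afford only $k=O(\log S/\log\log\Delta)$ nested observations, and we construct two markings that $k$ nested observations cannot separate. Nested sampling in the style of~\cite{ABIW09,AKO11} loses logarithmic factors at each nesting, and our argument shows that some such loss is necessary.

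Several ingredients come from earlier work. We obtain a convolution by starting the stream with random blocks and conditioning on the memory states between them. This device is due to Hosseini, Lovett and Yaroslavtsev~\cite{HLY19}; see~\cite{LNW14,JLY26} for related reductions from streaming algorithms to linear sketches. We need only four blocks and do not use these reductions. Each step of our recursive marking contrasts ``all at once'' with ``one at a time'', as in multiparty set disjointness~\cite{AMS99,BJKS04}, and we use superadditivity of information as in~\cite{BJKS04}.

We do not determine the exact space complexity of a constant-factor approximation. Also, while our bound covers linear sketches and all sketches that can be maintained in a stream, it does not cover the arbitrary two-party sketches allowed in Problem~49.

\section{Preliminaries}

\noindent\textbf{Notation.} We write $[\Delta]=\{0,\dots,\Delta-1\}$ and $\log=\log_2$. Information is measured in nats. The unit vector of a grid point $p$ is $e_p$. We view a distribution $\nu$ on integer vectors as a summable function, so that $d_{TV}(\mu,\nu)=\frac12\|\mu-\nu\|_1$. The point mass at the zero vector is $\delta_0$. The shift by $v$ is $(\tau_v\nu)(z)=\nu(z-v)$. Shifts commute with convolution, and $\|\mu*\nu\|_1\leq\|\mu\|_1\|\nu\|_1$ also for signed $\mu,\nu$.

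\medskip
\noindent\textbf{Earth Mover Distance.} For $x\in\R^{[\Delta]^2}$ with $\sum_px_p=0$, let $\emd{x}$ be the least cost of transporting the positive part of $x$ to its negative part under the Euclidean distance. This is a norm, and $\langle f,x\rangle\leq\lambda\emd{x}$ for every $\lambda$-Lipschitz function $f$. If $x_p$ is the number of red points minus the number of blue points at $p$, then $\EMD(R,B)=\emd{x}$.

\medskip
\noindent\textbf{EMD Estimation in a Stream.} The input is a sequence of at most $\Delta$ red and blue points, with equally many of each color at the end. A $D$-approximation algorithm reads it once and, with probability at least $2/3$, outputs a number between $\EMD(R,B)$ and $D\cdot\EMD(R,B)$. We charge only for the bits kept between updates, so randomness and computation are free. To \emph{insert} an integer vector $y$ means to go through the grid in a fixed order and insert $|y_p|$ copies of each $p$, red if $y_p>0$ and blue otherwise.

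Allowing repeated points is only a convenience. One can scale the grid by $\Delta^3$ and move the $i$-th arriving point by $(i,0)$. This makes all points distinct and changes the distance by at most $1/\Delta$ in the original units.

\medskip
We will use two standard facts from information theory, see, e.g.,~\cite{CT06}.

\begin{lemma}[Pinsker's inequality]\label{lem:pinsker}
Any two distributions satisfy $\KL(\mu\,\|\,\nu)\geq\frac12\|\mu-\nu\|_1^2$.
\end{lemma}

\begin{lemma}\label{lem:info}
Suppose that $\xi=(\xi_1,\dots,\xi_r)$ has independent coordinates, and let $\mu_\xi$ be the conditional law of $X$ given $\xi$. For every distribution $\rho$ we have $\sum_iI(\xi_i;X)\leq I(\xi;X)\leq\E\,\KL(\mu_\xi\,\|\,\rho)$.
\end{lemma}

\section{Earth Mover Distance Estimation}

This section gives the hard distributions and derives our lower bounds from them.

\begin{theorem}\label{thm:main}
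There is an absolute constant $C$ such that the following holds for all sufficiently large $\Delta$ and all $\kappa\geq1$. Suppose that a one-pass algorithm computes a $D$-approximation to EMD on $[\Delta]^2$ with $(\log\Delta)^\kappa$ bits of space. Then $D\geq(\log\Delta)^{2^{-C\kappa}}/(C\kappa)$.
\end{theorem}

Taking $\kappa=(\log\log\log\Delta)/(4C)$ gives the following.

\begin{corollary}
Every one-pass algorithm with approximation factor $D\leq2^{\sqrt{\log\log\Delta}}$ uses $(\log\Delta)^{\Omega(\log\log\log\Delta)}$ bits of space.
\end{corollary}

\paragraph{Parameters.} Let $L=\log\Delta$. We may assume that $\kappa\leq\log L$, since otherwise the claimed bound is below $1$. Set
\[
S=\lceil L^\kappa\rceil,\qquad
k=1+\Big\lceil\frac{136\log S}{\log L}\Big\rceil,\qquad
A=\big\lfloor L^{2^{-k-2}}\big\rfloor .
\]
As $k=O(\kappa)$, it suffices to prove $D\geq A/(240k)$, and we may assume that $A\geq2$. Further set
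\[
W=A^{2^k-1},\quad m=\lceil\sqrt L\rceil,\quad K=S^6,\quad G=S^{69},\quad M=2G^{2m},\quad b=MS .
\]
Note that $A\leq W\leq L^{1/4}$, so $W/S=o(1/A)$. All asymptotic notation refers to $\Delta\to\infty$ and is uniform in $\kappa$.

\paragraph{The Marking Process.} We first define, for $t\in\{0,1\}$, a random set of marked times in $\{0,\dots,W-1\}$. Let $A_i=A^{2^{k-i}}$ for $1\leq i\leq k$, so that $W=A_1\cdots A_k$. A block of order $0$ is a single time. Blocks of order $i$ are formed by grouping the blocks of order $i-1$ into consecutive runs of $A_i$. Each block gets a \emph{type} in $\{0,1\}$, and the unique block of order $k$ has type $t$. From the top down, each block of order $i\geq1$ independently draws a \emph{pattern} in $\{0,1\}^{A_i}$, which lists the types of its sub-blocks:
\begin{itemize}
\item a block of type $1$ draws a uniformly random standard unit vector;
\item a block of type $0$ draws the all-ones vector with probability $1/A_i$, and the zero vector otherwise.
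\end{itemize}
In both cases, each single entry of the pattern equals $1$ with probability $1/A_i$. A time is \emph{marked} if it has type $1$.

The \emph{state} $\omega_j=(\pi_1,\dots,\pi_k)$ at time $j$ consists of the patterns of the blocks of orders $1,\dots,k$ containing $j$. If we draw each pattern when its block begins, we see that $(\omega_j)$ is a time-inhomogeneous Markov chain whose transitions do not depend on $t$. For $1\leq r\leq k$, let $[\omega_j]_r$ consist of $\pi_1,\dots,\pi_{r-1}$ and the type of the block of order $r-1$ containing $j$. Thus $[\omega_j]_1$ says whether $j$ is marked, and $[\omega_j]_{r+1}$ determines $[\omega_j]_r$.

\begin{lemma}\label{lem:chain}
The marking process has the following properties.
\begin{enumerate}
\item[(a)] For each $j$, the law of $[\omega_j]_k$ does not depend on $t$.
\item[(b)] For $j<j'$ and $r<k$, the law of $[\omega_{j'}]_r$ given $\omega_j$ depends only on $[\omega_j]_{r+1}$.
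\item[(c)] If $t=1$, some time is always marked. If $t=0$, this has probability at most $k/A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The variable $[\omega_j]_k$ is generated from a single entry of the top pattern, which gives (a).

For (b), suppose first that $j$ and $j'$ lie in the same block of order $r$. The future of that block is generated from $\pi_1,\dots,\pi_r$, which are part of $[\omega_j]_{r+1}$. Otherwise, the block of order $r$ containing $j'$ draws its pattern after time $j$. Then $[\omega_{j'}]_r$ is generated from a single entry of this pattern, and the law of that entry does not depend on the type of the block.

For (c), a block of type $1$ always has a sub-block of type $1$. Let $c_i$ be the probability that a block of order $i$ and type $0$ contains a mark. Then $c_0=0$ and $c_i\leq1/A_i+A_ic_{i-1}$. Since $A_{i-1}=A_i^2$, induction gives $c_i\leq i/A_i$.
\end{proof}

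\paragraph{A Tree of Lines.} Let $r_j=(2b)^{W-j}$ for $0\leq j\leq W$. A \emph{line} of level $j$ is a horizontal interval of length $br_j$, divided into $b$ \emph{segments} of length $r_j$. The only line of level $0$ is $[0,br_0]\times\{0\}$. For $j<W$, each half of each segment of level $j$ carries $M$ lines of level $j+1$, namely its translates upward by $ir_{j+1}$ for $0\leq i<M$. These have the right length because $r_j/2=br_{j+1}$. The lines thus form a fixed tree in which each line of level below $W$ has $2bM$ children. All endpoints, and all midpoints of segments of levels below $W$, lie in $\cG=\{0,\dots,br_0\}^2$.

The \emph{box} of a segment of level $j$ is the axis-parallel square of side $r_j$ with the same center. We have $Mr_{j+1}=r_j/(2S)\leq r_j/4$. By induction on the level, we get two properties.
\begin{enumerate}
\item[(B1)] Boxes of distinct segments of the same level have disjoint interiors.
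\item[(B2)] If a segment descends from a segment $\sigma$ of level $j$, then its box lies in the left or the right half of the box of $\sigma$, within vertical distance $r_j/4$ of $\sigma$.
\end{enumerate}

\paragraph{The Hard Distributions.} For $t\in\{0,1\}$, the distribution $\cD_t$ produces a vector $x+Z\in\Z^{\cG}$ as follows.
\begin{enumerate}
\item Let $n_0=0$, and draw the \emph{profile} $n_1,\dots,n_W$ independently and uniformly from $\{1,\dots,m\}$. Define the positive integers
\[
\phi_j=G^{(2W-j)m-n_j},\qquad \ell_j=\phi_j/\phi_{j+1}=G^{m+n_{j+1}-n_j}\leq M/2 .
\]
For a segment $\sigma$ of level $j<W$, let $v_\sigma=\phi_j\,(e_{\mathrm{left}(\sigma)}-2e_{\mathrm{mid}(\sigma)}+e_{\mathrm{right}(\sigma)})$.

\item Grow a random subtree $\cT$ of lines. The root receives the initial state of the marking process of type $t$. A line $u\in\cT$ of level $j<W$ is \emph{marked} if its state says that time $j$ is marked. Each segment $\sigma$ of $u$ independently selects $2\ell_j$ children:
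\begin{itemize}
\item if $u$ is unmarked, it selects a uniformly random set of $\ell_j$ lines on each half, independently;
\item if $u$ is marked, it draws a uniform sign $s_\sigma$ and selects a uniformly random set of $2\ell_j$ lines, on the left half if $s_\sigma=1$ and on the right half if $s_\sigma=-1$.
\end{itemize}
If $j+1<W$, each selected child independently gets a state by one step of the chain from the state of $u$.

\item Let $x=\sum s_\sigma v_\sigma$, where the sum is over all segments of marked lines in $\cT$.

\item Let $q_j=G^{jm+n_j}/M^j$. For $0\leq j<W$ and $1\leq i\leq4$, let
\[
Z_{j,i}=\sum_{\sigma\text{ of level }j}(\xi_{\sigma,i}+K\xi'_{\sigma,i})\,v_\sigma .
\]
This sum is over all segments of level $j$, whether in $\cT$ or not. Given the profile, the $\xi_{\sigma,i}$ and $\xi'_{\sigma,i}$ are independent Bernoulli variables of mean $\beta_j=q_j/(SK)$, independent of Step~2. The \emph{noise} is $Z=\sum_{j,i}Z_{j,i}$.
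\end{enumerate}

We record some consequences, for a fixed profile. Let $p_j=\ell_j/M$. Given that a line of level $j$ is in $\cT$, and whatever its state, any two distinct children $c,c'$ satisfy
\begin{equation}\label{eq:pairs}
\Pr[c\in\cT]=p_j,\qquad \Pr[c,c'\in\cT]\leq2p_j^2 .
\end{equation}
So each line of level $j$ is in $\cT$ with probability $p_0\cdots p_{j-1}=q_j$. The tree $\cT$ has exactly $N_j=(2b)^j\phi_0/\phi_j$ lines of level $j$, and hence
\[
N_j\cdot br_j\phi_j=\Phi,\qquad\text{where }\Phi:=br_0\phi_0\text{ does not depend on the profile.}
\]
It is important that $q_j$, the vectors $v_\sigma$ of level $j$, and the law of $Z_{j,i}$ depend on the profile only through $n_j$.

Finally, let $U$ be $4(K+1)\phi_0$ times the total number of segments. Then $U$ bounds the $\ell_1$ norm of each $Z_{j,i}$ and of each signed sum of distinct vectors $v_\sigma$. Let $\rho$ be the distribution on $\Z^{\cG}$ with
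\[
\rho(y)\propto\exp\big(-\|y\|_1/(KU)\big).
\]
Each coordinate of a sample from $\rho$ has expected absolute value at most $KU$. Both $|\cG|$ and $KU$ are $2^{O(Wm\log S)}=\Delta^{o(1)}$, and in particular $\cG\subseteq[\Delta]^2$.

\paragraph{Lower Bound.} The first lemma says that $\cD_0$ and $\cD_1$ look alike once we add four vectors about which little is known. We prove it in Section~\ref{sec:tv}.

\begin{lemma}\label{lem:tv}
Suppose that $Y_1,\dots,Y_4$ are independent of each other and of the construction above, and that their laws satisfy $\rho_i\leq2^{S+7}\rho$ pointwise. Then the laws of $x+Z+Y_1+\dots+Y_4$ for $t=0$ and for $t=1$ have total variation distance $o(1)$, uniformly in $\rho_1,\dots,\rho_4$.
\end{lemma}

The second lemma says that an approximation to EMD separates the two distributions.

\begin{lemma}\label{lem:gap}
Under $\cD_0$ we have $\emd{x+Z}\leq60k\Phi/A$ with probability at least $0.95$. Under $\cD_1$ we have $\emd{x+Z}\geq\Phi/4$ with probability $1-o(1)$.
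\end{lemma}

\begin{proof}
Call a marked line of $\cT$ \emph{first} if it has no marked proper ancestor. Let $\cov$ be the sum of $1/N_j$ over the first lines, where $j$ is the level of the line. This is the fraction of root-to-leaf paths of $\cT$ that meet a mark. We claim that
\begin{equation}\label{eq:cov}
\tfrac12\Phi\cdot\cov\ \leq\ \emd{x}\ \leq\ 2\Phi\cdot\cov+2\Phi W/S .
\end{equation}

For the upper bound, let $u\in\cT$ have level $j$ and put $\partial u=\phi_j(e_{\mathrm{right}(u)}-e_{\mathrm{left}(u)})$. Then $\emd{\partial u}=\Phi/N_j$. For $j<W$, let $x_u$ be the contribution of the segments of $u$ to $x$, and consider
\[
E_u=\partial u-\sum_{c\in\cT\text{ a child of }u}\partial c\;-\;x_u .
\]
If we slide the children vertically onto $u$, this vector becomes zero. Indeed, if $u$ is unmarked, each half of each segment receives children of total weight $\ell_j\phi_{j+1}=\phi_j$. If $u$ is marked, one half of $\sigma$ receives weight $2\phi_j$, and $\phi_j(e_{\mathrm{right}(\sigma)}-e_{\mathrm{left}(\sigma)})$ minus the contribution of these children equals $s_\sigma v_\sigma$. The sliding moves mass $4\phi_j$ per segment by at most $r_j/(2S)$, so $\emd{E_u}\leq2\Phi/(SN_j)$.

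Now sum over all lines $u\in\cT$ of levels below $W$ that are marked or have a marked ancestor. The terms $x_u$ add up to $x$, and the terms $E_u$ have total norm at most $2\Phi W/S$. The remaining terms telescope to the sum of $\partial u$ over the first lines, minus the sum of $\partial c$ over their descendants of level $W$ in $\cT$. Each of these two sums has norm at most $\Phi\cdot\cov$.

For the lower bound, let $\sigma$ be a segment of level $j$ on a first line, with center $(c_1,c_2)$, and define
\[
f_\sigma(p_1,p_2)=\max\Big\{0,\ \min\big\{r_j/2-|p_1-c_1|,\ r_j-2|p_2-c_2|\big\}\Big\}.
\]
This function is $2$-Lipschitz and vanishes outside the open box of $\sigma$. By (B1) and (B2) these open boxes are disjoint, so $f=-\sum_\sigma s_\sigma f_\sigma$ is also $2$-Lipschitz. We have $\langle f_\sigma,v_\sigma\rangle=-\phi_jr_j$. Let $\sigma'\neq\sigma$ be any other segment that contributes to $x$. If $\sigma'$ descends from $\sigma$, then $f_\sigma$ is affine along $\sigma'$ by (B2). Otherwise $\sigma'$ lies in the box of a different segment of a first line, and $f_\sigma$ vanishes on it. In both cases $\langle f_\sigma,v_{\sigma'}\rangle=0$. Hence $\langle f,x\rangle=\Phi\cdot\cov$, which proves~\eqref{eq:cov}.

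The states along a uniformly random root-to-leaf path of $\cT$ follow the marking process. By Lemma~\ref{lem:chain}(c), $\cov=1$ if $t=1$, and $\E\,\cov\leq k/A$ if $t=0$. There are $bN_j/q_j$ segments of level $j$, each with $\emd{v_\sigma}\leq\phi_jr_j$. So $\E\emd{Z_{j,i}}\leq(K+1)\beta_j\Phi/q_j\leq2\Phi/S$, and $\E\emd{Z}\leq8\Phi W/S$. Since $W/S=o(1/A)$, we get $\E\emd{x+Z}\leq3k\Phi/A$ under $\cD_0$. Both statements now follow from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $D<A/(240k)$. Draw a uniform bit $t$, a vector $x+Z$ from $\cD_t$, and independent vectors $y_1,\dots,y_4$ from $\rho$. Insert, in this order,
\[
y_1,\quad y_2,\quad y_3,\quad y_4,\quad z=x+Z-y_1-y_2-y_3-y_4 .
\]
The five vectors add up to $x+Z$, whose coordinates sum to zero. So the colors are balanced and $\EMD(R,B)=\emd{x+Z}$. The expected number of points is $\Delta^{o(1)}$, so there are at most $\Delta$ with probability $1-o(1)$. On longer streams we let the algorithm act arbitrarily within its space bound. By Lemma~\ref{lem:gap}, comparing the output with $\Phi/4$ recovers $t$ with probability at least $0.6$. By averaging, we can fix the random bits of the algorithm so that this still holds.

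Let $a_0$ be the initial memory state and $a_i$ the state after $y_i$. Let $F_i$ be the set of vectors whose insertion leads from $a_{i-1}$ to $a_i$. There are at most $2^S$ states, so for each $i$ the probability that $\rho(F_i)<2^{-S-7}$ is at most $2^{-7}$. Condition on a sequence $a_1,\dots,a_4$ for which this happens for no $i$. The conditioning event is the product set $F_1\times\dots\times F_4$, and it does not involve $t$, $x$ or $Z$. Hence the vectors $Y_i=-y_i$ satisfy the hypothesis of Lemma~\ref{lem:tv}. The output is a function of $a_4$ and $z$, so it recovers $t$ with conditional probability at most $1/2+o(1)$. The overall success probability is then at most $1/2+4\cdot2^{-7}+o(1)<0.6$, a contradiction.
\end{proof}

\paragraph{Linear Sketches.} We next pass from bits to the number of real linear measurements.

\begin{theorem}\label{thm:linear}
Suppose that $\Pi$ is a random real matrix with at most $(\log\Delta)^\kappa$ rows, where $\kappa\geq1$. Suppose that for every $x\in\R^{[\Delta]^2}$ with zero sum, a $D$-approximation to $\emd{x}$ can be computed from $\Pi$ and $\Pi x$ with probability at least $3/4$. Then the bound of Theorem~\ref{thm:main} holds, with a larger constant $C$.
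\end{theorem}

\begin{proof}
We may assume that $D\leq\log\Delta$, and that the rows of $\Pi$ are orthonormal and have zero sum. Let $\tilde\Pi$ be $\Pi$ with its entries rounded to multiples of $\Delta^{-8}$. A streaming algorithm can maintain $\tilde\Pi x$ with $O((\log\Delta)^{\kappa+1})$ bits, and $\|\tilde\Pi x-\Pi x\|_2\leq\Delta^{-6}$ because $\|x\|_1\leq\Delta$.

Let $g$ be $\Delta^{-5}$ times a standard Gaussian vector in the zero-sum subspace. Given $\Pi$, the vectors $\tilde\Pi x+\Pi g$ and $\Pi(x+g)$ have total variation distance $O(1/\Delta)$. So decoding the former gives a $D$-approximation to $\emd{x+g}$ with probability $3/4-o(1)$. With probability $1-o(1)$ we have $\emd{g}\leq1/\Delta$, while a nonzero integer vector has norm at least $1$. We output $0$ if the estimate is below $1/2$, and twice the estimate otherwise. This is a $4D$-approximation, and Theorem~\ref{thm:main} applies with $\kappa+2$ in place of $\kappa$.
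\end{proof}

\section{Indistinguishability of the Hard Distributions}\label{sec:tv}

We now prove Lemma~\ref{lem:tv}. Fix $\rho_1,\dots,\rho_4$. We will split $x$ into a head, made of the segments to which these laws are sensitive, and a residual.

\paragraph{The Residual.} We need the following lemma. It says that if a random symmetric shift barely changes a distribution on average, then most individual shifts barely change it.

\begin{lemma}\label{lem:pointwise}
Let $\nu$ and $\bar\rho$ be distributions on $\Z^{\cG}$ with $\nu\leq e^{4S}\bar\rho$, where $\bar\rho$ is the convolution of $\rho$ with some distribution. Let $V$ be a symmetric random integer vector with $\|V\|_1\leq U$, and let $\gamma=\|\E\,\tau_V\nu-\nu\|_1$. Then
\[
\E\|\tau_V\nu-\nu\|_1=O\big(\sqrt{S(\gamma+1/K)}\big).
\]
\end{lemma}

\begin{proof}
Let $\tilde\nu=\nu+\bar\rho/K$ and $h=\ln(K\tilde\nu/\bar\rho)$. Then $0\leq h\leq\ln(1+Ke^{4S})=O(S)$. By summation by parts and the symmetry of $V$,
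\[
\E\,\langle\tau_V\tilde\nu-\tilde\nu,\ \tau_Vh-h\rangle
=2\,\langle\tilde\nu-\E\,\tau_V\tilde\nu,\ h\rangle
=O\big(S(\gamma+1/K)\big).
\]
Now fix $v$ with $\|v\|_1\leq U$. The pointwise bound $e^{-1/K}\rho\leq\tau_v\rho\leq e^{1/K}\rho$ is preserved by convolution, so it holds for $\bar\rho$. Therefore $\tau_vh-h$ differs from $\ln(\tau_v\tilde\nu/\tilde\nu)$ by at most $1/K$ everywhere. The measure $\tilde\nu$ has mass at most $2$. Applying Lemma~\ref{lem:pinsker} in both directions to its normalization gives
\[
\langle\tau_v\tilde\nu-\tilde\nu,\ \tau_vh-h\rangle\geq\tfrac12\|\tau_v\tilde\nu-\tilde\nu\|_1^2-4/K .
\]
Hence $\E\|\tau_V\tilde\nu-\tilde\nu\|_1^2=O(S(\gamma+1/K))$. The lemma follows from the Cauchy--Schwarz inequality and $\|\tau_v\nu-\nu\|_1\leq\|\tau_v\tilde\nu-\tilde\nu\|_1+2/K$.
\end{proof}

\begin{lemma}\label{lem:residual}
For each $j<W$ and each value of $n_j$ there is a set $\cH(j,n_j)$ of segments of level $j$, depending only on $j$, $n_j$ and $\rho_1,\dots,\rho_4$, such that
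\begin{equation}\label{eq:headsize}
q_j\,|\cH(j,n_j)|\leq32S^{32}
\end{equation}
and the following holds for every profile and both values of $t$. Let $V_j$ be the contribution to $x$ of the segments of level $j$ outside $\cH(j,n_j)$, and let $\nu$ be the law of $\sum_{i=1}^4(Y_i+Z_{j,i})$. Then $\E\|\tau_{V_j}\nu-\nu\|_1=O(S^{-3/2})$.
\end{lemma}

\begin{proof}
Let $\nu_i$ be the law of $Y_i+Z_{j,i}$, so that $\nu=\nu_1*\nu_2*\nu_3*\nu_4$. Define the \emph{sensitivity} of a segment $\sigma$ of level $j$ by
\[
d_\sigma=\sum_{i=1}^4\Big(\|\tau_{v_\sigma}\nu_i-\nu_i\|_1^2+\|\tau_{Kv_\sigma}\nu_i-\nu_i\|_1^2\Big).
\]

We first bound the total sensitivity. Given the Bernoulli variables that define $Z_{j,i}$, the law of $Y_i+Z_{j,i}$ is pointwise at most $2^{S+7}e^{1/K}\rho\leq e^S\rho$. By Lemma~\ref{lem:info}, the sum of $I(\xi;Y_i+Z_{j,i})$ over these variables $\xi$ is at most $S$. Consider one of them, let $v\in\{v_\sigma,Kv_\sigma\}$ be the vector it multiplies, and let $\nu_i^-$ be the law of $Y_i+Z_{j,i}$ given $\xi=0$. Then $\nu_i=(1-\beta_j)\nu_i^-+\beta_j\tau_v\nu_i^-$. By Lemma~\ref{lem:pinsker} and $\beta_j\leq1/2$,
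\[
I(\xi;Y_i+Z_{j,i})\geq\beta_j\,\KL(\tau_v\nu_i^-\,\|\,\nu_i)
\geq\frac{\beta_j}{8}\|\tau_v\nu_i^--\nu_i^-\|_1^2
\geq\frac{\beta_j}{8}\|\tau_v\nu_i-\nu_i\|_1^2 .
\]
Summing over all the variables and over $i$ gives $\beta_j\sum_\sigma d_\sigma\leq32S$, that is,
\begin{equation}\label{eq:sens}
q_j\sum_\sigma d_\sigma\leq32S^2K .
\end{equation}
Let $\cH(j,n_j)=\{\sigma:d_\sigma>K^{-4}\}$. Then~\eqref{eq:headsize} follows from~\eqref{eq:sens}.

Next fix $\sigma\notin\cH(j,n_j)$ and write $\tau=\tau_{v_\sigma}$. We use the operator identity
\[
K(\tau-1)=(\tau^K-1)-\sum_{a=0}^{K-1}(\tau^a-1)(\tau-1).
\]
The $a$-th summand is a sum of $a$ shifts of $(\tau-1)^2$. When we apply $(\tau-1)^2$ to $\nu_1*\nu_2$, we can place one difference on each factor. Hence
\[
\|(\tau-1)(\nu_1*\nu_2)\|_1
\leq\frac{\|(\tau^K-1)\nu_1\|_1}{K}+K\,\|(\tau-1)\nu_1\|_1\,\|(\tau-1)\nu_2\|_1
\leq\frac{\sqrt{d_\sigma}}{K}+Kd_\sigma
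\leq\frac{2\sqrt{d_\sigma}}{K}.
\]
The same bound holds for $\nu_3*\nu_4$. Placing one difference on each of the two pairs, we get
\begin{equation}\label{eq:second}
\Big\|\frac{\tau+\tau^{-1}}{2}\,\nu-\nu\Big\|_1=\frac12\|(\tau-1)^2\nu\|_1\leq\frac{2d_\sigma}{K^2}.
\end{equation}

Now condition on the lines of $\cT$ of level $j$ and on their states. Then $V_j$ is a sum of fixed vectors $v_\sigma$ with independent uniform signs. We add these terms one at a time and use that convolution with a distribution does not increase the $\ell_1$ norm. By~\eqref{eq:second}, the quantity $\gamma=\|\E\,\tau_{V_j}\nu-\nu\|_1$, where the expectation is over the signs only, is at most $2K^{-2}$ times the sum of $d_\sigma$ over the segments of level $j$ in $\cT$. Each segment is in $\cT$ with probability $q_j$, so~\eqref{eq:sens} gives $\E\gamma\leq64S^2/K=64S^{-4}$.

Finally, apply Lemma~\ref{lem:pointwise}, taking for $\bar\rho$ the convolution of four copies of $\rho$ with the law of $\sum_iZ_{j,i}$. Removing the conditioning by Jensen's inequality gives the bound $O(S^{-3/2})$.
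\end{proof}

\paragraph{The Head.} Call the segments in the sets $\cH(j,n_j)$ \emph{head segments}, and let $x^{\mathrm{head}}=x-\sum_jV_j$ be their contribution to $x$. From now on we use only~\eqref{eq:headsize} and the fact that $\cH(j,n_j)$ depends on no other entry of the profile.

\begin{lemma}\label{lem:head}
The total variation distance between the laws of $x^{\mathrm{head}}$ for $t=0$ and for $t=1$, given the profile, has expectation $o(1)$.
\end{lemma}

\begin{proof}
The proof has three steps. We identify the lines at which the algorithm can make an observation and show that few of them are nested. We then show that the other lines act almost linearly on distributions. Lastly we apply Lemma~\ref{lem:chain}.

\medskip
\noindent\emph{Step 1: few nested observations.} Write $q_j(n)$ for the value of $q_j$ when $n_j=n$. For a line $u$ of level $j<W$, define
\[
\Psi(u)=\sum_{j'=j}^{W-1}\sum_{n}q_{j'}(n)\cdot\#\{\sigma\in\cH(j',n):\sigma\text{ lies on }u\text{ or on a descendant of }u\},
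\]
where $n$ ranges over all possible values of $n_{j'}$. This number does not depend on the profile. By~\eqref{eq:headsize},
\begin{equation}\label{eq:psi}
\sum_{u\text{ of level }j}\Psi(u)\leq Wm\cdot32S^{32}\leq S^{33}.
\end{equation}
Given the profile, call $u$ \emph{hot} if $\Psi(u)/q_j\geq S^{-34}$, and \emph{cold} otherwise. Call a hot line \emph{tuned} if $\Psi(u)/q_j\leq S^{34}$. \emph{Discard} a head segment if more than $k$ lines are hot on the path from the root to its own line, ends included. The other head segments are \emph{kept}.

We claim that $\cT$ contains a discarded segment with probability $o(1)$, over the profile and $\cT$, for either value of $t$. A hot line that is not tuned lies in $\cT$ with probability $q_j<\Psi(u)/S^{34}$. By~\eqref{eq:psi}, the probability that $\cT$ contains such a line is at most $W/S$.

If $\cT$ contains no such line, then a discarded segment of level $j$ in $\cT$ has at least $k-1$ tuned ancestors among the levels $1,\dots,j-1$. Consecutive values of $q_i(n)$ differ by the factor $G>S^{68}$. So a fixed line of level $i\geq1$ is tuned for at most one of the $m$ values of $n_i$, whatever the rest of the profile. Fix $n_j$ and a segment in $\cH(j,n_j)$. The entries $n_1,\dots,n_{j-1}$ remain independent and uniform, so the segment has $k-1$ such tuned ancestors with probability at most
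\[
(W/m)^{k-1}\leq L^{-(k-1)/4}\leq S^{-34}.
\]
For all values of these entries, the segment lies in $\cT$ with the same probability $q_j(n_j)$. By~\eqref{eq:headsize}, the expected number of such segments in $\cT$ is at most $32WS^{-2}$. This proves the claim.

It now suffices to fix the profile and compare the two laws of the contribution of the kept segments to $x$.

\medskip
\noindent\emph{Step 2: linearizing the cold lines.} Let $u$ be a line of level $j$, and suppose that $u\in\cT$ has state $\omega$. Let $X_u$ be the contribution to $x$ of the kept segments on $u$ and its descendants, and let $\cL_u(\omega)$ be its conditional law. Let $\mu(u)$ be the expected number of these segments that are in $\cT$. By~\eqref{eq:pairs}, $\mu(u)$ does not depend on $\omega$, and
\[
\mu(u)\leq\Psi(u)/q_j .
\]
In particular, a cold line has $\mu(u)<S^{-34}$ and carries no kept segment itself. On level $W$ we put $\cL_u=\delta_0$ and $\mu(u)=0$.

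The law $\cL_u(\omega)$ arises by the following \emph{exact rule}. Using only whether $u$ is marked, draw the signs and select the children of $u$. Then add the contribution of the kept segments of $u$ to independent vectors $X_c$, one for each selected child $c$, where $X_c$ has law $\E[\cL_c(\omega_{j+1})\mid\omega_j=\omega]$.

Define modified laws $\cM_u(\omega)$ from the bottom up. On level $W$ let $\cM_u=\delta_0$. At a hot line, apply the exact rule with $\cM_c$ in place of $\cL_c$. At a cold line, let
\begin{equation}\label{eq:linear}
\cM_u(\omega)=\delta_0+p_j\sum_{c}\Big(\E[\cM_c(\omega_{j+1})\mid\omega_j=\omega]-\delta_0\Big),
\end{equation}
where $c$ ranges over all $2bM$ children of $u$. By induction, $\cM_u(\omega)$ gives mass at most $\mu(u)$ to nonzero vectors. So~\eqref{eq:linear} is indeed a probability distribution.

At a cold line, let us compare~\eqref{eq:linear} with the exact rule applied to the laws $\cM_c$. Put $X_c=0$ for unselected children, and let $J$ be the number of nonzero $X_c$. For any set $F$ of nonzero vectors,
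\[
\Big|\mathbf 1\Big[\sum_cX_c\in F\Big]-\sum_c\mathbf 1[X_c\in F]\Big|\leq J(J-1).
\]
The expectations of the two terms on the left are the probabilities of $F$ under the two laws. By~\eqref{eq:pairs},
\[
\E\,J(J-1)\leq2p_j^2\sum_{c\neq c'}\mu(c)\mu(c')\leq2\mu(u)^2 .
\]
Sets containing the zero vector are handled by taking complements. So the two laws are within total variation distance $2\mu(u)^2$.

Let $\mathrm{err}(u)=\max_\omega d_{TV}(\cL_u(\omega),\cM_u(\omega))$. Coupling the selected children one by one gives
\[
\mathrm{err}(u)\leq p_j\sum_c\mathrm{err}(c)+2\mu(u)^2\,\mathbf 1[u\text{ is cold}].
\]
We unroll this recursion and use $q_j\mu(u)\leq\Psi(u)$ and~\eqref{eq:psi} to obtain
\begin{equation}\label{eq:err}
\mathrm{err}(\mathrm{root})\leq\sum_{j<W}\ \sum_{u\text{ cold of level }j}2q_j\mu(u)^2\leq2S^{-34}\cdot WS^{33}=2W/S .
\end{equation}

\medskip
\noindent\emph{Step 3: the modified laws agree exactly.} The functions $\cM_u$ do not depend on $t$, since the transitions of the chain do not. Define the \emph{rank} of a line $u$ as the largest number of hot lines on a downward path from $u$ to a line with a kept segment, ends included. If there is no such path, the rank is $0$ and $\cM_u=\delta_0$. Otherwise the rank is at least $1$, because lines with a kept segment are hot. By the rule for discarding, every rank is at most $k$.

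We claim that if $u$ is hot, of level $j$ and rank $r\geq1$, then $\cM_u(\omega_j)$ depends only on $[\omega_j]_r$. We use induction on $r$. By the exact rule, $\cM_u(\omega_j)$ is determined by whether $u$ is marked and by the laws $\E[\cM_c(\omega_{j+1})\mid\omega_j]$ of its children. Expand such a law by~\eqref{eq:linear} until only hot lines remain. By the Markov property it takes the form
\begin{equation}\label{eq:expand}
\delta_0+\sum_w\alpha_w\Big(\E[\cM_w(\omega_{j(w)})\mid\omega_j]-\delta_0\Big).
\end{equation}
Here each $w$ is a hot proper descendant of $u$, of level $j(w)$, and the coefficients $\alpha_w$ do not depend on any state. Each $w$ has rank at most $r-1$. Terms of rank $0$ vanish, which settles the case $r=1$. In the other terms, $\cM_w$ depends only on $[\omega_{j(w)}]_{r-1}$ by induction. By Lemma~\ref{lem:chain}(b), the law~\eqref{eq:expand} then depends only on $[\omega_j]_r$. This proves the claim.

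The same expansion at the root writes $\E\,\cM_{\mathrm{root}}(\omega_0)$ as a fixed affine combination of $\delta_0$ and of laws $\E\,\cM_w(\omega_{j(w)})$ with $w$ hot. By the claim and Lemma~\ref{lem:chain}(a), none of these depends on $t$. Together with~\eqref{eq:err} and Step~1, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tv}]
Fix the profile. The vector $Z+Y_1+\dots+Y_4$ is then independent of $x$ and of its splitting, and its law $\Lambda$ does not depend on $t$. For each $j$, $\Lambda$ is the convolution of the law $\nu$ in Lemma~\ref{lem:residual} with the law of the noise on the other levels. Hence $\E\|\tau_{V_j}\Lambda-\Lambda\|_1=O(S^{-3/2})$. For every outcome of $\cT$, the states and the signs, the triangle inequality gives
\[
\|\tau_x\Lambda-\tau_{x^{\mathrm{head}}}\Lambda\|_1\leq\sum_{j<W}\|\tau_{V_j}\Lambda-\Lambda\|_1 .
\]
So for either value of $t$, replacing $x$ by $x^{\mathrm{head}}$ changes the law of $x+Z+Y_1+\dots+Y_4$ by $O(WS^{-3/2})=o(1)$ in total variation distance. After this replacement, the distance between the two laws is at most the distance between the two laws of $x^{\mathrm{head}}$. The profile has the same distribution for both values of $t$. Averaging over it and applying Lemma~\ref{lem:head} finishes the proof.
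\end{proof}

\end{document}
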